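\documentclass[11pt]{article}
\usepackage{amsmath, amssymb}

\title{The resolution property for smooth quotient stacks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\def\Spec{\operatorname{Spec}}
\def\Hom{\operatorname{Hom}}
\def\End{\operatorname{End}}
\def\Map{\operatorname{Map}}
\def\arrow{\rightarrow}
\def\eps{\varepsilon}
\def\qed{\ QED \vspace{0.15in}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}
\maketitle

{\bf Abstract. }We show that a smooth algebraic stack with affine diagonal over a field has the resolution property if and only if it is the quotient of an algebraic space by an affine group. There is no condition on separatedness, on the characteristic, or on the dimension of the stabilizers. It follows that an orbifold has the resolution property exactly when its diagonal is affine. For a smooth Artin stack in characteristic zero with affine diagonal and generically trivial stabilizer, the resolution property can be tested on one object, the cotangent complex. (Mathematics Subject Classification: Primary 14A20, Secondary 14L30.)

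\section{Introduction}

A noetherian stack has the resolution property if each of its coherent sheaves is a quotient of a vector bundle. Totaro proved that, for normal stacks with affine stabilizers, this property characterizes the quotients of quasi-affine schemes by $GL(n)$ (\cite{Totaro}, Theorem 1.1), and Gross removed the hypotheses ``normal'' and ``noetherian'' \cite{Gross}. The characterization is exact, but quasi-affineness is hard to check. It is much easier to present a stack as the quotient of some algebraic space, since this only asks for one vector bundle on which the stabilizers act faithfully. We prove that for smooth stacks the easier condition is enough, once the diagonal is known to be affine.

\begin{theorem}
\label{main}
Let $X$ be a smooth algebraic stack of finite type over a field $k$, with affine stabilizer groups at closed points. The following are equivalent.

(1) $X$ has the resolution property.

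(2) $X\cong W/GL(n)$ for some quasi-affine scheme $W$ and some $n$.

(3) $X$ has affine diagonal, and $X\cong Z/G$ for some algebraic space $Z$ and some affine group scheme $G$, both of finite type over $k$.
\end{theorem}

The equivalence of (1) and (2), and the fact that they imply (3), are Totaro's (\cite{Totaro}, Theorem 1.1 and Proposition 1.3). What we prove is that (3) implies (1).

By an {\it orbifold }we mean a smooth Deligne-Mumford stack of finite type over $k$ whose stabilizer is trivial on a dense open substack. It need not be separated, its stabilizer need not be finite over it, and it need not have a coarse moduli space. Every smooth algebraic space of finite type is an orbifold.

\begin{theorem}
\label{orb}
An orbifold $X$ has the resolution property if and only if it has affine diagonal. In that case, $X/G$ has the resolution property for every action on $X$ of an affine group scheme $G$ of finite type over $k$.
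\end{theorem}

Totaro's second main theorem gives the resolution property for orbifolds with finite stabilizer whose coarse moduli space is a scheme with affine diagonal (\cite{Totaro}, Theorem 1.2). Theorem \ref{orb} replaces those hypotheses by a necessary one. It answers all three questions in the introduction of \cite{Totaro} when $X$ is an orbifold, while Theorem \ref{main} answers the second of them for all quotient stacks.

The reason that orbifolds are quotient stacks is that they have a tangent bundle and higher jet bundles. A smooth Artin stack has only a tangent complex. In characteristic zero, that turns out to be the whole difference. Let us say that the cotangent complex of a smooth stack has a {\it global resolution }if it is isomorphic in the derived category to a two-term complex of vector bundles in degrees 0 and 1.

\begin{theorem}
\label{cot}
Let $X$ be a smooth algebraic stack of finite type over a field of characteristic zero, with affine diagonal and generically trivial stabilizer. Then $X$ has the resolution property if and only if its cotangent complex has a global resolution.
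\end{theorem}

Because Theorem \ref{orb} covers non-separated orbifolds, it also leads to a characterization of the resolution property with no restriction on singularities.

\begin{corollary}
\label{embed}
Let $X$ be a Deligne-Mumford stack of finite type over a field, for example a scheme or an algebraic space. Then $X$ has the resolution property if and only if it is a closed substack of an orbifold with affine diagonal.
\end{corollary}

This is an analogue for vector bundles of Hausen's theorem that a variety has an ample family of line bundles if and only if it embeds in a smooth toric prevariety with affine diagonal \cite{Hausen}.

{\bf Remarks. }(1) The condition on the diagonal cannot be left out of Theorem \ref{main}(3). The affine plane with doubled origin is a smooth scheme without the resolution property.

(2) The implication from (3) to (1) extends to regular quotient stacks of finite type over any regular ring containing a field (Corollary \ref{regular}). We prove nothing in mixed characteristic.

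(3) We do not decide which smooth stacks with nontrivial generic stabilizer are quotient stacks. In particular, we leave open whether every smooth Deligne-Mumford stack with affine diagonal has the resolution property. For $\mu_n$-gerbes over a scheme, being a quotient stack is a question about the surjectivity of the Brauer map (\cite{EHKV}, Theorem 3.6).

The proof of Theorem \ref{main} has two parts. In section \ref{codim}, line bundles and elementary transformations produce a presentation $X=Z/G$ in which $Z$ is quasi-affine outside a subset of codimension at least 2. The resulting map $f$ from $Z$ to an affine variety may contract that subset, or identify different points of it. In sections \ref{series} and \ref{jets} we show that a point of $Z$ can nonetheless be recovered, as an algebraic function, from finitely many Taylor coefficients of $f$ at that point. The Taylor coefficients are regular functions on a principal bundle over $X$, and this gives the required vector bundles. The remaining results are deduced in sections \ref{orbifolds} and \ref{cotangent}.

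\tableofcontents

\section{Earlier work on smooth stacks}

For smooth schemes, line bundles are enough. A regular noetherian scheme with affine diagonal has an ample family of line bundles, by Borelli and Illusie in the separated case and by Brenner and Schr\"oer in general, and so it has the resolution property (see \cite{Totaro}, section 2). Thomason proved the equivariant version \cite{Thomason}. Thus Theorem \ref{main} was known when $Z$ is a smooth {\it scheme}. Totaro's theorem on orbifolds is proved by reducing to that case, and this is where he uses the assumption that the coarse moduli space is a scheme. A smooth algebraic space, by contrast, can have too few line bundles to separate its points.

Edidin, Hassett, Kresch, and Vistoli characterized the quotients of algebraic spaces by the existence of a faithful vector bundle, and showed that orbifolds are such quotients (\cite{EHKV}, Lemma 2.12 and Theorem 2.18). They also showed that a stack with quasi-finite diagonal and the resolution property is a quotient stack. Theorem \ref{main} contains a converse for smooth stacks. Kresch and Vistoli proved that smooth, separated, generically tame Deligne-Mumford stacks with quasi-projective coarse space are quotient stacks \cite{KV}.

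Other results concern low dimension or low codimension. Schr\"oer and Vezzosi \cite{SV} and Gross \cite{Grosssurf} proved the resolution property for separated surfaces, and Mathur extended it to algebraic spaces and normal tame stacks of dimension 2 \cite{Mathur}. Mathur and Schr\"oer proved it away from codimension three under mild hypotheses \cite{MS}. Their introduction lists smooth algebraic spaces of dimension three as an open case.

Our proof takes the argument for Proposition \ref{big} from \cite{Totaro}, section 5, and Lemma \ref{faithful} is the equivariant form of \cite{EHKV}, Theorem 2.18. The bundles of formal coordinates in section \ref{jets} are those of Gelfand and Kazhdan \cite{GK}. Section \ref{series} combines Newton's method with the Artin-Rees lemma, in the tradition of Elkik \cite{Elkik}. The essential input there is Huneke's uniform Artin-Rees theorem \cite{Huneke}.

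\section{Proof of Theorem \ref{main}, first reductions}
\label{first}

As in \cite{LMB}, algebraic stacks and algebraic spaces have quasi-compact and separated diagonal. An open substack is {\it big }if its complement has codimension at least 2. A vector bundle is {\it faithful }if the stabilizer group scheme of every geometric point acts faithfully on its fiber, or equivalently if its bundle of frames is an algebraic space. A stack of finite type over $k$ has the form $Z/G$ in Theorem \ref{main}(3) if and only if it has a faithful vector bundle (\cite{EHKV}, Lemma 2.12).

Let $X$ be a smooth stack satisfying (3). We may assume that $k$ is algebraically closed. Indeed, let $M$ be a coherent sheaf on $X$. A surjection from a vector bundle onto $M_{\overline{k}}$ is defined over a finite extension $k'$ of $k$. Its direct image on $X$ is a surjection from a vector bundle onto $M\otimes_k k'$, which maps onto $M$. We may also assume that $X$ is connected, hence irreducible. These assumptions remain in force until Theorem \ref{main} is proved in section \ref{jets}.

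Many of our vector bundles will come from the following standard observation.

\begin{lemma}
\label{torsor}
Let $\alpha:Z\arrow X$ be a principal bundle for an affine group scheme $G$ of finite type over $k$, and let $M$ be a coherent sheaf on $X$. There is a map $E\arrow M$ from a vector bundle on $X$ which is surjective at $\alpha(z)$ for every point $z$ at which $\alpha^*M$ is spanned by its global sections.
\end{lemma}

{\bf Proof. }The regular representation of $G$ is a filtered union of finite-dimensional representations, so $\alpha_*O_Z$ is a filtered union of vector bundles $V_i$. Therefore
$$H^0(Z,\alpha^*M)=H^0(X,M\otimes \alpha_*O_Z)=\varinjlim \Hom(V_i^*,M).$$
The section corresponding to $\varphi:V_i^*\arrow M$ is the image under $\alpha^*\varphi$ of the tautological section of $\alpha^*V_i^*$. The subsheaf of $\alpha^*M$ spanned by global sections is spanned by finitely many of them. Take the sum of the corresponding maps $\varphi$. \qed

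\section{From an algebraic space to a quasi-affine scheme, in codimension one}
\label{codim}

By a {\it frame bundle }$\alpha:Z\arrow X$ we mean the fiber product of the bundles of frames of finitely many vector bundles on $X$, at least one of which is faithful. So $Z$ is a principal bundle for a product of general linear groups. It is a smooth irreducible algebraic space with affine diagonal. Adding a vector bundle to the list gives a {\it larger }frame bundle $Z'\arrow Z$. The goal of this section is:

\begin{proposition}
\label{big}
Some frame bundle over $X$ contains a big open subspace which is a quasi-affine scheme.
\end{proposition}

\begin{lemma}
\label{principal}
An effective divisor $D$ on a frame bundle $Z$ pulls back to the divisor of a regular function on some larger frame bundle.
\end{lemma}

{\bf Proof. }The space $Z$ is open in the total space $p:V\arrow X$ of a vector bundle. Since $V$ is smooth, the closure of $D$ is a Cartier divisor, and so $O(D)$ extends to a line bundle $N$ on $V$. Let $L$ be the restriction of $N$ to the zero section. Then $N\otimes p^*L^{-1}$ is trivialized along the zero section. A vector bundle over a regular affine scheme has the same Picard group and the same units as its base. So over any smooth affine chart of $X$ the trivialization extends uniquely to $V$, and by uniqueness these extensions descend. Thus $O(D)\cong \alpha^*L$, and it suffices to add $L$ to the list. \qed

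\begin{lemma}
\label{generic}
Let $K$ be a coherent sheaf on $X$, and let $S$ be an irreducible component of its support, of codimension at most 1 in $X$. Some map from a vector bundle to $K$ is surjective at the generic point of $S$.
\end{lemma}

{\bf Proof. }Let $\alpha:Z\arrow X$ be a frame bundle, let $T\subset Z$ be the closed subspace defined by the annihilator of $\alpha^*K$, and let $\eta$ be the generic point of $\alpha^{-1}(S)$. Since $T$ has a dense open subscheme (\cite{Stacks}, Tag 06NH), $\eta$ has an affine open neighborhood $T'$ in $T$.

Consider an irreducible component of $T-T'$. Either it is a prime divisor in $Z$, not containing $\eta$, or it has codimension at least 2. In the second case it lies in infinitely many prime divisors, as one sees on an \'etale chart, and at most one of them contains $\eta$. So there is an effective divisor $D$ on $Z$ which contains $T-T'$ but not $\eta$.

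On $Z-D$, the sheaf $\alpha^*K$ is a coherent sheaf on the quasi-affine scheme $T-D\subset T'$, and so it is spanned by its sections over $Z-D$. By Lemma \ref{principal}, on a larger frame bundle the inverse image of $Z-D$ has the form $\{g\neq 0\}$ for a regular function $g$. Sections over that open set extend to global sections after multiplication by a power of $g$. Hence the pullback of $K$ is spanned by global sections on $\{g\neq 0\}$, and we conclude by Lemma \ref{torsor}. \qed

The next step is an elementary transformation along a divisor.

\begin{lemma}
\label{elementary}
For every torsion-free coherent sheaf $M$ on $X$, some map from a vector bundle to $M$ is surjective on a big open substack.
\end{lemma}

{\bf Proof. }By Lemma \ref{generic}, there is a generically surjective map $E_0\arrow M$ from a vector bundle. Choose an effective divisor $D$ on $X$ whose ideal annihilates the cokernel on a big open substack. On that substack, the image of $E_0(D)\arrow M(D)$ contains the subsheaf $M$ of $M(D)$. Let $F\subset E_0(D)$ be the inverse image of $M$. Then $F\arrow M$ is surjective on a big open substack, $F$ contains $E_0$, and $K:=F/E_0$ is supported in $D$.

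Applying Lemma \ref{generic} to the divisorial components of the support of $K$, we get a map $E_1\arrow K$ from a vector bundle which is surjective on a big open substack. Let $E=F\times_K E_1$. This is an extension of $E_1$ by $E_0$, hence a vector bundle. The maps $E\arrow F$ and $E_1\arrow K$ have the same cokernel. So $E\arrow F\arrow M$ is the desired map. \qed

{\bf Proof of Proposition \ref{big}. }We follow \cite{Totaro}, section 5, with Lemma \ref{elementary} in place of the resolution property. Start with any frame bundle $\alpha:Z_1\arrow X$. There is a finite surjective morphism $\pi:A\arrow Z_1$ from a scheme (\cite{LMB}, Theorem 16.6), which we can take to be integral and normal. Cover $A$ by finitely many affine open sets $A_i$, let $J_i$ be the ideal sheaf of $A-A_i$, and put $C=\pi_*(\oplus J_i)$.

Since $\alpha$ is affine, $\alpha^*\alpha_*C\arrow C$ is surjective. The torsion-free sheaf $\alpha_*C$ is the union of its coherent subsheaves (\cite{LMB}, Proposition 15.4), so $\alpha^*M\arrow C$ is surjective for one such subsheaf $M$. By Lemma \ref{elementary}, choose a map $E\arrow M$ from a vector bundle which is surjective on a big open substack $X^{\circ}$. Let $Z\arrow Z_1$ be the frame bundle obtained by adding $E$, and let $B=A\times_{Z_1}Z$. Write $Z^{\circ}$ and $B^{\circ}$ for the inverse images of $X^{\circ}$. Then $Z^{\circ}$ is big in $Z$.

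The bundle $E$ becomes trivial on $B$, and $\pi^*C$ maps onto $\oplus J_i$. So each ideal $J_iO_B$ is spanned by global sections at all points of $B^{\circ}$. For a global section $g$ of $J_iO_B$, the set $\{g\neq 0\}$ is a principal open subset of the affine scheme $A_i\times_{Z_1}Z$. These affine sets cover $B^{\circ}$, and hence $B^{\circ}$ is quasi-affine.

Let $z\in Z^{\circ}$. The finite fiber of $B^{\circ}$ over $z$ lies in an affine open set $\{g\neq 0\}$ with $g\in O(B^{\circ})$. Since $Z^{\circ}$ is normal and $B^{\circ}$ is integral, the norm $h$ of $g$ is a regular function on $Z^{\circ}$, which is nonzero exactly at the points over which $g$ has no zero. So $h(z)\neq 0$, and the inverse image of $\{h\neq 0\}$ is a principal open subset of $\{g\neq 0\}$. A noetherian algebraic space with a finite surjective cover by an affine scheme is affine (Chevalley's theorem; \cite{Stacks}, Tag 07VP). Thus $Z^{\circ}$ is covered by affine open sets $\{h\neq 0\}$, which means that it is a quasi-affine scheme. \qed

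\section{Recovering a point from a Taylor expansion}
\label{series}

This section is about power series. We use the following theorem of Huneke (\cite{Huneke}, Theorem 4.12). {\it Let $S$ be a noetherian local ring, and let $M'\subset M$ be finitely generated $S$-modules. There is an integer $c$ such that
$$I^iM\cap M'\subset I^{i-c}M'$$
for all ideals $I$ of $S$ and all $i\geq c$.} It will be essential that $c$ does not depend on $I$.

Write $t=(t_1,\ldots,t_d)$ and $S=k[[\eps,t]]$. Let $f\in k[[t]]^N$, and let $F=(F_1,\ldots,F_r)$ be polynomials over $k$ in $N$ variables with $F(f)=0$. Let $a$ be the Jacobian matrix of $f$, and let $b$ be the Jacobian matrix of $F$ evaluated at $f$. Congruences between vectors are meant entry by entry.

\begin{lemma}
\label{newton}
Suppose that the sequence
$$0\arrow k[[t]]^d\overset{a}{\longrightarrow} k[[t]]^N\overset{b}{\longrightarrow} k[[t]]^r$$
is exact. Then there are integers $m\geq n\geq 2$ with the following properties.

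(1) Let $P\in S^N$ satisfy $F(P)\equiv 0$ modulo $(t)^m$ and $P\equiv f$ modulo $(\eps^m)+(t)^m$. Then there is a $\gamma\in S^d$ such that $\gamma\equiv t$ modulo $(\eps)+(t)^n$ and $f(\gamma)\equiv P$ modulo $(t)^n$.

(2) Let $\gamma,\gamma'\in S^d$ both be congruent to $t$ modulo $(\eps^m)+(t)^n$. If $f(\gamma)\equiv f(\gamma')$ modulo $(t)^n$, then $\gamma\equiv\gamma'$ modulo $(t)$.
\end{lemma}

Exactness cannot be omitted. For $f=(t_1,t_1t_2)$, which contracts a divisor, (1) fails with $P=(t_1,t_1t_2+\eps^m)$. This is why we dealt with codimension one first.

{\bf Proof. }The sequence stays exact after tensoring with $S$. Let $c\geq 1$ be a constant in Huneke's theorem for both submodules $a(S^d)\subset S^N$ and $b(S^N)\subset S^r$. Put
$$n=3c+2,\qquad \nu=n+c,\qquad m=2\nu+c.$$
For $j\geq 1$, let $I_j=(\eps^j)+(t)$. Thus $I_1$ is the maximal ideal, and $I_j^2\subset I_{j+1}$.

Call $\gamma\in S^d$ admissible if $\gamma\equiv t$ modulo $I_1^2$. Substituting such a $\gamma$ for $t$, and fixing $\eps$, is an automorphism of $S$. So the matrices $a(\gamma)$ and $b(\gamma)$ again form an exact sequence. Their images have the same constant $c$, because $c$ works for all ideals.

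We prove (1). Fix $I=I_j$. Suppose that $\gamma$ is admissible and that $w:=P-f(\gamma)$ lies in $I^iS^N$, where $\nu\leq i<2\nu$. Since $F(f(\gamma))=0$, Taylor's formula gives $F(P)\equiv b(\gamma)w$ modulo $I^{2i}$. Both $m$ and $2i$ are at least $i+1+c$, and so $b(\gamma)w\in I^{i+1+c}S^r$. By the choice of $c$, we have $b(\gamma)w=b(\gamma)w'$ for some $w'\in I^{i+1}S^N$. By exactness and the choice of $c$ again,
$$w-w'=a(\gamma)v\qquad\text{for some } v\in I^{i-c}S^d\subset I^nS^d.$$
Then $\gamma+v$ is admissible, and $P-f(\gamma+v)\equiv w'$ modulo $I^{2i-2c}$. Since $2i-2c\geq i+1$, the new error lies in $I^{i+1}S^N$.

Repeating this step $\nu$ times takes the error from $I_j^{\nu}$ into $I_j^{2\nu}\subset I_{j+1}^{\nu}$, and then we can begin again with $I_{j+1}$. We start with $\gamma_1=t$, for which the error lies in $I_1^{\nu}$ by hypothesis. The result is a sequence of admissible vectors $\gamma_j$ with
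$$f(\gamma_j)\equiv P \pmod{I_j^{\nu}},\qquad \gamma_{j+1}\equiv\gamma_j \pmod{I_j^n}.$$
Both $I_j^{\nu}$ and $I_j^n$ are contained in $(\eps^j)+(t)^n$. So the $\gamma_j$ converge $\eps$-adically modulo $(t)^n$, and any lift $\gamma$ of the limit satisfies (1).

For (2), note that $\gamma$ is admissible and that $v:=\gamma'-\gamma$ lies in $I_1^{c+1}S^d$. Suppose that $v\in I_j^iS^d$, where $c+1\leq i<2c+2$. Taylor's formula gives $a(\gamma)v\equiv f(\gamma')-f(\gamma)$ modulo $I_j^{2i}$. Both $n$ and $2i$ are at least $i+1+c$, so $a(\gamma)v\in I_j^{i+1+c}S^N$. Since $a(\gamma)$ is injective, the choice of $c$ gives $v\in I_j^{i+1}S^d$. Thus $v\in I_j^{c+1}S^d$ implies
$$v\in I_j^{2c+2}S^d\subset I_{j+1}^{c+1}S^d.$$
By induction, the entries of $v$ lie in $\bigcap_j I_j=(t)$. \qed

\section{From codimension one to the whole stack}
\label{jets}

We now finish the proof of Theorem \ref{main}. By Proposition \ref{big}, fix a frame bundle $\alpha:Z\arrow X$, with group $G$, which has a big quasi-affine open subscheme $Z^{\circ}$. Let $d=\dim Z$. Choose a locally closed embedding $Z^{\circ}\arrow A^N$, with image $Y^{\circ}$ and closure $Y$. Since $Z$ is normal, the embedding extends to a morphism $f:Z\arrow Y$. Let $F=(F_1,\ldots,F_r)$ generate the ideal of $Y$.

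The hypothesis that the diagonal is affine enters through the following lemma.

\begin{lemma}
\label{hartogs}
We have $f^{-1}(Y^{\circ})=Z^{\circ}$. Moreover, let $g_1,g_2:T\arrow Z$ be morphisms from a normal noetherian algebraic space such that $fg_1=fg_2$ and $g_1^{-1}(Z^{\circ})$ is big in $T$. Then $g_1=g_2$.
\end{lemma}

{\bf Proof. }First, two morphisms from a normal noetherian algebraic space $T$ to $Z$ are equal if they agree on a big open subspace. Indeed, their equalizer is affine over $T$, because $Z$ has affine diagonal. A section of an affine morphism over a big open subspace of $T$ extends to $T$, because regular functions do.

Apply this to the inclusion of $f^{-1}(Y^{\circ})$ in $Z$ and to the composite $f^{-1}(Y^{\circ})\arrow Y^{\circ}\cong Z^{\circ}\subset Z$. They agree on $Z^{\circ}$, hence everywhere, which proves the first statement. It follows that $g_1$ and $g_2$ both map $g_1^{-1}(Z^{\circ})$ into $Z^{\circ}$. So they agree on that big open subspace, and therefore on $T$. \qed

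For $m\geq 2$, let $D_m=\Spec k[t_1,\ldots,t_d]/(t)^m$. For a smooth algebraic space $T$ of dimension $d$, let $T_m\subset \Map(D_m,T)$ be the open subspace of maps whose derivative at the origin is invertible. Call the image of the origin the {\it center }of such a map. Taking the center makes $T_m$ a principal bundle over $T$ for the group $\Gamma_m$ of automorphisms of $D_m$ fixing the origin. This group is smooth, connected, and affine. For an \'etale morphism $U\arrow T$, we have $U_m=U\times_T T_m$.

In particular, $Z_m$ is smooth and irreducible. The action of $G$ on $Z$ induces an action on $Z_m$ commuting with $\Gamma_m$, and so $Z_m\arrow X$ is a principal $(G\times\Gamma_m)$-bundle.

Composition with $f$ maps $Z_m$ to the affine space $\Map(D_m,A^N)$ of $N$-tuples $P$ of polynomials in $t$ of degree less than $m$. This map is a locally closed embedding on $Z^{\circ}_m$. Let $Q_m$ be the normalization of the closure of the image. Then $Q_m$ is a normal affine variety, and we have a morphism
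$$j:Z_m\arrow Q_m$$
which identifies $Z^{\circ}_m$ with a dense open subset of $Q_m$. The universal tuple $P$ on $Q_m$ satisfies $F(P)\equiv 0$ modulo $(t)^m$, since this holds on $Z^{\circ}_m$. So its constant term is a morphism $p:Q_m\arrow Y$. The composite $pj$ is $f$ applied to the center.

\begin{proposition}
\label{lift}
Let $z$ be a closed point of $Z$. There are an integer $m$, a closed point $z_m\in Z_m$ over $z$, an affine \'etale neighborhood $\Omega\arrow Q_m$ of $j(z_m)$, and a morphism $\rho:\Omega\arrow Z$ such that $f\rho$ is the composite of $\Omega\arrow Q_m$ with $p$.
\end{proposition}

{\bf Proof. }Choose an \'etale morphism $U\arrow Z$ from a connected affine scheme, a point $u\in U$ over $z$, and an isomorphism $\widehat{O}_{U,u}\cong k[[t]]$. We write $f$ also for the composite $U\arrow Y$ and for its expansion in $k[[t]]^N$.

Pulling back the Jacobian presentation of $\Omega^1_Y$ to $U$ and dualizing, we see that the kernel of $b:O_U^N\arrow O_U^r$ is $(f^*\Omega^1_Y)^*$. The derivative $T_U\arrow (f^*\Omega^1_Y)^*$ is a map of reflexive sheaves which is an isomorphism over $Z^{\circ}$, hence everywhere. So the hypothesis of Lemma \ref{newton} holds. Take $m$ and $n$ from that lemma. The coordinates $t$ define points $u_m\in U_m$ and $u_n\in U_n$. Let $z_m$ be the image of $u_m$, and let $q=j(z_m)$.

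Choose a dense open subset $Z'\subset Z^{\circ}$ over which $U\arrow Z$ is finite \'etale, of degree $e$. Let $H$ be the Galois group of a Galois closure of the field extension $k(U_m)/k(Z_m)$, and let $\widetilde{Q}$ be the normalization of $Q_m$ in that Galois closure. Let $\widetilde{Q}'\subset\widetilde{Q}$ be the inverse image of the open subset $Z'_m\subset Q_m$. The pullback of $U_n\arrow Z_n$ along $\widetilde{Q}'\arrow Z'_m\arrow Z_n$ is a trivial covering with $e$ sheets. Its sections are morphisms
$$\rho_1,\ldots,\rho_e:\widetilde{Q}'\arrow U_n,$$
and $H$ permutes them.

Embed the affine variety $U_n$ as an open subset of a projective variety $\overline{U}_n$. Let $W\subset \widetilde{Q}\times(\overline{U}_n)^e$ be the closure of the graph of $(\rho_1,\ldots,\rho_e)$. Then $W\arrow\widetilde{Q}$ is projective, it is an isomorphism over $\widetilde{Q}'$, and each $\rho_i$ extends to a morphism $W\arrow\overline{U}_n$. Fix a point $\tilde{q}\in\widetilde{Q}$ over $q$. Since $\widetilde{Q}$ is normal, the fiber $W_{\tilde{q}}$ is connected, by Zariski's main theorem.

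We claim that {\it for each closed point $w\in W_{\tilde{q}}$, there is exactly one $i$ such that $\rho_i(w)=u_n$.}

Choose an arc $\lambda:\Spec k[[\eps]]\arrow W$ which sends the closed point to $w$ and the generic point into $\widetilde{Q}'$. After replacing $\eps$ by $\eps^m$, the arc is constant modulo $\eps^m$. Its image in $Q_m$ gives a tuple $P\in k[[\eps]][t]^N$ which satisfies the hypotheses of Lemma \ref{newton}(1). Its generic point gives a point $\delta$ of $Z'_m$ over the field $K=k((\eps))$, with $f\circ\delta=P$. The $K$-points $\rho_i\lambda$ are the $e$ distinct lifts to $U_n$ of the truncation $\delta_n\in Z_n(K)$.

The vector $\gamma$ supplied by Lemma \ref{newton}(1) defines a $k[[\eps]]$-point of $U_n$ through $u_n$, such that $f\circ\gamma\equiv P$ modulo $(t)^n$. Over $K$, its center maps to $P(0)\in Y^{\circ}(K)$, and so it lies over $Z^{\circ}$ by Lemma \ref{hartogs}. Since $f$ is an embedding on $Z^{\circ}$, the $K$-point $\gamma$ is a lift of $\delta_n$. Thus $\gamma=\rho_i\lambda$ for some $i$, first over $K$ and then over $k[[\eps]]$ because $\overline{U}_n$ is separated. So $\rho_i(w)=u_n$.

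Next, suppose that $\rho_i(w)=\rho_{i'}(w)=u_n$. Then $\rho_i\lambda$ and $\rho_{i'}\lambda$ are arcs in $U_n$ through $u_n$ which are constant modulo $\eps^m$. They are represented by vectors $\gamma$ and $\gamma'$ congruent to $t$ modulo $(\eps^m)+(t)^n$, with $f(\gamma)\equiv P\equiv f(\gamma')$ modulo $(t)^n$. By Lemma \ref{newton}(2), they have the same center in $U$. Over $K$ they also have the same image $\delta_n$ in $Z_n$. As $U_n=U\times_Z Z_n$, they are equal over $K$, and hence $i=i'$. The claim is proved.

The claim says that the closed sets $\rho_i^{-1}(u_n)\cap W_{\tilde{q}}$ form a partition of $W_{\tilde{q}}$. By connectedness, one of them, say the first, is all of $W_{\tilde{q}}$, and the others are empty. Since $W\arrow\widetilde{Q}$ is proper, $\rho_1$ maps the inverse image of some neighborhood $V$ of $\tilde{q}$ into the affine variety $U_n$. The direct image of $O_W$ is $O_{\widetilde{Q}}$, so $\rho_1$ descends to a morphism $V\arrow U_n$.

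The stabilizer $H_{\tilde{q}}$ preserves $W_{\tilde{q}}$ and permutes the $\rho_i$. It must therefore fix $\rho_1$. Take $V$ to be affine and invariant under $H_{\tilde{q}}$. Then $\rho_1$ descends to $V/H_{\tilde{q}}$. The morphism $V/H_{\tilde{q}}\arrow \widetilde{Q}/H=Q_m$ is \'etale at the image of $\tilde{q}$ (\cite{SGA1}, V.2.2). Let $\Omega$ be an affine neighborhood of that point on which it is \'etale, and let $\rho$ be the composite $\Omega\arrow U_n\arrow U\arrow Z$. The required equality of morphisms to $Y$ holds over $Z'_m$ by construction, and hence on all of $\Omega$. \qed

We return to the proof of Theorem \ref{main}. Let $M$ be a coherent sheaf on $X$, and let $z$ be a closed point of $Z$. Take $m$, $z_m$, $\Omega$ and $\rho$ from Proposition \ref{lift}, and put
$$T=Z_m\times_{Q_m}\Omega.$$
This algebraic space is \'etale over $Z_m$. It has two morphisms to $Z$,
$$g_1:T\arrow Z_m\arrow Z,\qquad g_2:T\arrow\Omega\overset{\rho}{\arrow} Z,$$
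and $fg_1=fg_2$. Since $g_1$ is smooth, $g_1^{-1}(Z^{\circ})$ is big in $T$. So $g_1=g_2$, by Lemma \ref{hartogs}.

It follows that the pullback $M_T$ of $M$ to $T$ is pulled back from the affine scheme $\Omega$. In particular, it is spanned by global sections. By flat base change,
$$H^0(T,M_T)=H^0(Z_m,M_{Z_m})\otimes_{O(Q_m)}O(\Omega).$$
Hence $M_{Z_m}$ is spanned by its global sections at every point in the image of $T$, including $z_m$. Apply Lemma \ref{torsor} to the principal $(G\times\Gamma_m)$-bundle $Z_m\arrow X$. We get a map from a vector bundle on $X$ to $M$ which is surjective at $\alpha(z)$, and therefore on an open neighborhood of $\alpha(z)$.

As $z$ varies, these neighborhoods cover $X$. Finitely many suffice, and the sum of the corresponding vector bundles maps onto $M$. Theorem \ref{main} is proved. \qed

Note that if $g:X'\arrow X$ is an affine morphism of noetherian stacks and $X$ has the resolution property, then so does $X'$. Indeed, a coherent sheaf $M$ on $X'$ is a quotient of $g^*g_*M$, hence of the pullback of a coherent subsheaf of $g_*M$. This lets us pass from smooth stacks to regular ones.

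\begin{corollary}
\label{regular}
Let $R$ be a regular noetherian ring containing a field. Let $Z$ be a regular algebraic space of finite type over $R$, with affine diagonal and with an action of $GL(n)$ over $R$. Then $Z/GL(n)$ has the resolution property.
\end{corollary}

{\bf Proof. }Let $k$ be the prime field. By Popescu's theorem (\cite{Stacks}, Tag 07GC), $R$ is a filtered colimit of smooth $k$-algebras $R_i$. The space $Z$ with its action descends to a space $Z_i$ of finite type with affine diagonal over some $R_i$. Put $Z_l=Z_i\otimes_{R_i}R_l$ for $l\geq i$. The morphism $Z\arrow Z_l$ is affine. By Theorem \ref{main} and the preceding remark, it suffices to show that for large $l$ its image lies in the invariant open subspace where $Z_l$ is smooth over $k$.

We check this on an \'etale cover $U_i=\Spec R_i[x_1,\ldots,x_s]/J$ of $Z_i$. Its base change $U$ to $R$ is regular. So $U$ is covered by finitely many open sets $\{h\neq 0\}$ of $\Spec R[x]$, on each of which $J$ is generated by elements $g_1,\ldots,g_c\in J$ that form part of a regular system of parameters at every point of $U$. Since $k$ is perfect, the differentials $dg_1,\ldots,dg_c$ over $k$ are linearly independent at those points. They are then also independent at the images of those points in $\Spec R_l[x]$. For large $l$, the element $h$ comes from $R_l[x]$, and $g_1,\ldots,g_c$ generate $JR_l[x]$ on $\{h\neq 0\}$. The Jacobian criterion finishes the proof. \qed

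\section{Orbifolds: proofs of Theorem \ref{orb} and Corollary \ref{embed}}
\label{orbifolds}

From now on $k$ is again an arbitrary field. If a group $G$ acts on a stack $X$, the quotient $X/G$ is a stack over $BG$ with fiber $X$. That is all we use about the action.

\begin{lemma}
\label{faithful}
Let an affine group scheme $G$ of finite type over $k$ act on an orbifold $X$. Then $X/G$ has a faithful vector bundle.
\end{lemma}

{\bf Proof. }The morphism $X/G\arrow BG$ is smooth, with unramified diagonal. Its sheaf of relative principal parts of order $m$ is a vector bundle $\mathcal{P}^m$ on $X/G$, which pulls back to the bundle of $m$-jets of functions on $X$. The kernels of the action of the stabilizer group of $X$ on these jet bundles form a decreasing sequence of closed subgroups. The sequence becomes constant, and we claim that its final term is trivial.

Since the stabilizers of $X$ are reduced finite groups, it suffices to consider an automorphism $g$ of a geometric point which acts trivially on all jets. Extend the base field so that $g$ is rational. Choose an \'etale cover of $X$ by an affine scheme $U$, and view $g$ as a point of $R=U\times_X U$ with equal source and target. The source and target maps $R\arrow U$ agree on the completion of $R$ at $g$. Since $R$ is smooth, they agree on the connected component $R_0$ containing $g$. So $R_0$ consists of automorphisms. It is \'etale over $U$ and the stabilizer is generically trivial, so $R_0$ meets the identity section. That section is open and closed in $R$, because $R\arrow U$ is \'etale and separated. Hence $g$ is the identity, as claimed.

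The kernel of the homomorphism from a stabilizer of $X/G$ to $G$ is a stabilizer of $X$. So for large $m$, the direct sum of $\mathcal{P}^m$ and a faithful representation of $G$ is a faithful vector bundle on $X/G$. \qed

{\bf Proof of Theorem \ref{orb}. }The resolution property implies that the diagonal is affine (\cite{Totaro}, Proposition 1.3). Conversely, let $X$ be an orbifold with affine diagonal. Both $X/G\arrow BG$ and $BG\arrow\Spec k$ are smooth with affine diagonal, and so $X/G$ is smooth with affine diagonal. By Lemma \ref{faithful} and Theorem \ref{main}, it has the resolution property. Taking $G$ trivial gives the statement for $X$. \qed

{\bf Proof of Corollary \ref{embed}. }A closed embedding is affine, so one direction follows from Theorem \ref{orb}.

Conversely, suppose that $X$ is nonempty and has the resolution property. By Totaro's theorem in the form proved by Gross \cite{Gross}, $X\cong W/GL(n)$ with $W$ quasi-affine of finite type over $k$. There is an equivariant locally closed embedding of $W$ in a representation $V$ of $GL(n)$ (\cite{Totaro}, section 3). After adding $n$ copies of the standard representation to $V$, the action on $V$ is generically free. Remove from $V$ the boundary $\overline{W}-W$, and also the closed set where the stabilizer has nonzero Lie algebra. The latter set does not meet $W$, since $X$ is a Deligne-Mumford stack. If $V'$ is the remaining open set, then $V'/GL(n)$ is an orbifold with affine diagonal, and it contains $X$ as a closed substack. \qed

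\section{The resolution property and the cotangent complex}
\label{cotangent}

Here we prove Theorem \ref{cot}. Let $T_X$ be the dual of the cotangent complex of $X$. It is perfect, with Tor-amplitude in $[-1,0]$. A global resolution amounts to an isomorphism of $T_X$ with a complex of vector bundles $V_1\arrow V_0$.

Suppose first that $X$ has the resolution property. Since $X$ is noetherian with affine diagonal, $T_X$ is represented by a complex of quasi-coherent sheaves (\cite{HNR}, Theorem C.1), and hence by a two-term complex of coherent sheaves $M_1\arrow M_0$. Choose a surjection $V_0\arrow M_0$ from a vector bundle, and let $V_1=M_1\times_{M_0}V_0$. Then $V_1\arrow V_0$ represents $T_X$. The bound on Tor-amplitude shows that $V_1$ is flat, hence a vector bundle.

Conversely, suppose that $T_X\cong [V_1\arrow V_0]$. Every vector bundle on $X$ has a kernel, a closed subgroup of the stabilizer group $I_X\arrow X$. The kernel of a direct sum is the intersection of the kernels. Since $I_X$ is noetherian, there is a vector bundle $E$ whose kernel is contained in the kernel of every vector bundle on $X$. Let $\alpha:X'\arrow X$ be its bundle of frames, so that $X=X'/GL(n)$. The stack $X'$ is smooth, with affine diagonal and generically trivial stabilizer. By the choice of $E$, the group $I_{X'}$ acts trivially on the pullback of every vector bundle on $X$. We will show that $X'$ is a Deligne-Mumford stack. The theorem then follows from Theorem \ref{orb}.

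The complex $T_{X'}$ is the pullback of the relative tangent complex $A$ of $X\arrow BGL(n)$, which fits in an exact triangle
$$\End(E)\arrow A\arrow T_X\arrow \End(E)[1].$$
Pulling back the triangle along $V_0\arrow T_X$ gives an extension $V$ of $V_0$ by $\End(E)$, together with a map $V\arrow A$ which is surjective on the cohomology sheaf in degree 0. So $V$ is a vector bundle on $X$, and $\alpha^*V\arrow T_{X'}$ is also surjective in degree 0.

Let $\pi:B\arrow X'$ be the total space of $\alpha^*V$. Since $I_{X'}$ acts trivially on $\alpha^*V$, we have $I_B=\pi^*I_{X'}$. Write $B[\eps]$ for $B\times\Spec k[\eps]/(\eps^2)$. Extensions of $\pi$ to $B[\eps]$ are classified, compatibly with pullback, by $H^0(B,\pi^*T_{X'})$ (\cite{Olsson}, Theorem 1.5). So the tautological section of $\pi^*\alpha^*V$ defines a morphism $\theta:B[\eps]\arrow X'$ extending $\pi$. It induces a homomorphism of affine group schemes over $B[\eps]$,
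$$(\pi^*I_{X'})[\eps]=I_{B[\eps]}\longrightarrow \theta^*I_{X'}.$$
This is an isomorphism modulo $\eps$, and its source is flat over $k[\eps]/(\eps^2)$. So it is an isomorphism.

Now let $U\arrow X'$ be a smooth morphism from an affine scheme, and let $I_U$ be the pullback of $I_{X'}$. Let $\partial$ be a $k$-derivation of $O(U)$, and let $\psi:U[\eps]\arrow U$ be the morphism given by $g\mapsto g+\eps\,\partial g$. Since $U$ is affine, the image of $\partial$ in $H^0(U,T_{X'}|_U)$ lifts to a section of $\alpha^*V$ over $U$, that is, to a morphism $U\arrow B$ over $X'$. The composite of $\psi$ with $U\arrow X'$ is then isomorphic to the composite of $U[\eps]\arrow B[\eps]$ with $\theta$. By the previous paragraph,
$$\psi^*I_U\cong I_U[\eps]$$
as group schemes over $U[\eps]$.

Let $\omega$ be the conormal sheaf of the identity section of $I_U$, and let $J\subset O(U)$ be its zeroth Fitting ideal. Both constructions commute with base change. So the elements $g+\eps\,\partial g$ with $g\in J$ generate the ideal $J\oplus\eps J$. Thus $\partial J\subset J$ for every derivation $\partial$.

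The ideal $J$ is the unit ideal on a dense open set, because the stabilizer is generically trivial. Suppose that it vanished at a closed point of $U$, and choose $g\in J$ with the least order of vanishing there. In characteristic zero, some derivative of $g$ has smaller order, a contradiction. So $J=O(U)$ and $\omega=0$. This means that the stabilizer of $X'$ is unramified, and so $X'$ is a Deligne-Mumford stack (\cite{LMB}, Theorem 8.1). Theorem \ref{cot} is proved. \qed

\end{document}
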